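\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\bC{\mathbb C}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}\def\tC{{\widetilde C}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ch}{ch}

\title{Subvarieties of twice the minimal class and a characterization of Prym varieties}
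\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brill--Noether locus $V^2$ of a Prym variety has codimension $3$ and twice the minimal class. We prove a converse. If a Hodge generic principally polarized abelian variety of dimension at least $8$ is not a Jacobian and contains a normal Gorenstein subvariety of this class, then it is a Prym variety and the subvariety is $V^2$. We also prove a sharp Castelnuovo bound for surfaces of twice the minimal class. In dimension $5$ it gives an intrinsic description of the image of the divisor of odd Prym semicanonical pencils.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $g$, and let $\theta$ be the class of $\Theta$. The \emph{minimal class} in codimension $c$ is $\theta^c/c!$. By Matsusaka's criterion, a curve of minimal class forces $A$ to be a Jacobian. Debarre \cite{De1} conjectured an analogue for subvarieties of higher dimension; see \cite{PP,Ch} for the approach by generic vanishing.

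For Prym varieties the relevant class is twice the minimal one. Curves of this class, such as the Abel--Prym curve, were classified by Welters \cite{We2}. A Prym variety contains a second natural example, the Brill--Noether locus $V^2$, of codimension $3$. It was studied in \cite{We1,DP,CLV,Ho}, and Lahoz and Naranjo \cite{LN} proved that it determines the double cover. These works start from a Prym variety. In the opposite direction, Lahoz, Naranjo and Rojas \cite[Question~7.6]{LNR} asked which abelian fivefolds contain a singular symmetric surface of twice the minimal class. Behind their question lies the problem of recognizing $V^2$ from its cohomology class.

This paper treats that problem for \emph{Hodge generic} ppav, that is, those with Mumford--Tate group $\mathrm{GSp}_{2g}$. Examples are a very general Jacobian, a very general Prym variety and, for $g\ge3$, a very general point of any divisor in $\cA_g$. Subvarieties are always integral, $\omega_X$ is the dualizing sheaf of $X$, and $P_a\in\Pic^0(A)$ corresponds to $a\in A$.

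\begin{thmIntr}\label{A}
Let $(A,\Theta)$ be a Hodge generic ppav of dimension $g\ge4$, and let $X\subset A$ be a subvariety of codimension $3$ and twice the minimal class. Assume one of the following:
\begin{enumerate}[{\rm (1)}]
\item $g\ge8$ and $X$ is normal and Gorenstein.
\item $g\ge8$ and $X$ is nonsingular in codimension $5$.
\item $H^0(X,\omega_X(-2\Theta)\otimes P_a)\ne0$ for some $a\in A$.
\end{enumerate}
Then either $(A,\Theta)$ is a Jacobian, or it is the Prym variety of an irreducible admissible cover and $X$ is a translate of its locus $V^2$.
\end{thmIntr}

The locus $V^2$ of a general Prym variety satisfies all three hypotheses. Hence, for $g\ge8$, the closure of the Prym locus equals the closure of the set of Hodge generic ppav containing a normal Gorenstein subvariety of class $\theta^3/3$. Unlike Welters' criterion, or the quadrisecant criterion of Grushevsky and Krichever \cite{GK}, this characterization assumes no curve in $A$ and no relation among theta functions. The closest result of this type known to us is Debarre's theorem on smooth subvarieties of codimension $2$ and small class in a general ppav \cite{De3}.

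For surfaces we need no hypothesis on the singularities.

\begin{thmIntr}\label{B}
Let $(A,\Theta)$ be a Hodge generic ppav of dimension $g\ge3$, and let $S\subset A$ be a surface of twice the minimal class.
\begin{enumerate}[{\rm (1)}]
\item One has $\chi(\omega_S)\le g^2-g+2$. If equality holds, then $\omega_S(-2\Theta)\otimes P_a$ has a nonzero section for some $a$, and is trivial if $S$ is normal.
\item If $g=5$ and equality holds, then either $A$ is a Jacobian, or $A$ is a Prym variety and $S$ is a translate of $V^2$.
\item Equality holds if $S$ is normal and symmetric, $h^1(\cO_S)=g$, and every $2$-torsion point on $S$ is a double point of $S$. If such a surface is smooth, then $g\le10$.
\end{enumerate}
\end{thmIntr}

The bound in (1) is attained for every $g$ (Remark~\ref{sharp}).

Let $\cT^o_6\subset\cR_6$ be the divisor of odd Prym semicanonical pencils, and let $\cN_0'\subset\cA_5$ be the branch divisor of the Prym map $\cP_6$. The question in \cite{LNR} is whether the closure $\cV$ of the locus of ppav containing a singular symmetric surface of twice the minimal class equals $\cN_0'\cup\overline{\cP_6(\cT^o_6)}$. Define $\cV_{\max}\subset\cV$ in the same way, using only surfaces with $\chi(\omega_S)=22$.

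\begin{corIntr}\label{C}
\begin{enumerate}[{\rm (1)}]
\item Up to translation, a very general ppav of dimension $5$ contains exactly $27$ surfaces of twice the minimal class with $\chi(\omega_S)=22$.
\item The divisorial components of $\cV_{\max}$ are $\cN_0'$ and $\overline{\cP_6(\cT^o_6)}$.
\end{enumerate}
\end{corIntr}

This describes $\overline{\cP_6(\cT^o_6)}$ without reference to curves. It does not settle the question in full: we do not classify surfaces with smaller $\chi$, nor components of higher codimension.

To prove Theorem~\ref{A} we attach to $X$ a two-term complex, and show that its Fourier--Mukai transform is a line bundle on an Abel--Prym curve. The main tool is a Grauert--M\"ulich theorem for tilt stability (Theorem~\ref{GM}).

\textbf{Structure of the paper.} Section~2 collects preliminaries, and Section~3 contains the restriction theorem. In Section~4 we prove Theorem~\ref{A} under hypothesis (3), and in Section~5 we show that (1) and (2) each imply (3). Theorem~\ref{B} is proved in Section~6, and Corollary~\ref{C} in Section~7.

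\section{Preliminaries}

The ground field is $\bC$. Unless otherwise stated, $(A,\Theta)$ is Hodge generic of dimension $g\ge3$, with $\Theta$ symmetric. Thus $A$ is simple, its primitive cohomology groups are irreducible Hodge structures, and its Hodge classes are multiples of powers of $\theta$.

\subsection{Prym varieties and the locus $V^2$}\label{prym}
An \emph{irreducible admissible cover} is a quotient $\tC\to C=\tC/\iota$ of an irreducible nodal curve by an involution whose fixed points are exactly the nodes, and which preserves each branch. If $p_a(\tC)=2g+1$, its Prym variety is a ppav of dimension $g$ \cite{Be}. The line bundles $M$ with norm $\omega_C$ and $h^0(M)$ odd form a torsor $P^-$ under it, and $V^2=\{M\in P^-\mid h^0(M)\ge3\}$.

Suppose that $C$ is smooth and not hyperelliptic. Then $V^2$ has codimension $3$ \cite{CLV,LN}. The cohomology of the Poincar\'e bundle over $P^-$ is locally computed by a skew matrix, whose submaximal Pfaffians define $V^2$ \cite{DP}. By the Buchsbaum--Eisenbud theorem $V^2$ is Gorenstein, and the kernel and cokernel are $L^{-1}$ and $\cI_{V^2}\otimes L$ with $L\equiv\theta$. Hence
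\begin{equation}\label{chV}
\omega_{V^2}\equiv2\theta,\qquad \ch(\cO_{V^2})=1-e^{-2\theta}-2\theta e^{-\theta}.
\end{equation}
For $g=5$ this gives $\chi=22$. If $g\ge5$ and $C$ is not trigonal, bielliptic or a plane quintic, then $V^2$ is irreducible and normal \cite{Ho}. For a general cover it is nonsingular in codimension $6$ \cite{We1}.

\subsection{The Fourier--Mukai transform}
Chern characters on a torus are integral. So for $F\in D^b(A)$ we have
\[
\ch(F)=\sum_k v_k(F)\,\theta^k/k!\qquad\text{with }v_k(F)\in\bZ .
\]
Let $\Phi$ be the Fourier--Mukai functor of $A$, with cohomology sheaves $\Phi^i$. Write $F^\vee$ for the derived dual and $*$ for convolution. By \cite{Mu},
\begin{gather*}
\Phi^2=(-1)^*[-g],\quad (\Phi F)^\vee=(-1)^*\Phi(F^\vee)[g],\quad \Phi(F\otimes G)=\Phi F*\Phi G\,[g],\\
\Phi(\cO(\Theta))=\cO(-\Theta),\qquad v_k(\Phi F)=(-1)^kv_{g-k}(F).
\end{gather*}
We use the cohomological rank functions $h^i(F\langle x\theta\rangle)$ of \cite{BPS,JP}. They are computed on any isogeny on which $x\theta$ becomes integral, by taking $h^i$ of a general twist and dividing by the degree. For $n\gg0$, \cite[\S2]{JP} gives
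\begin{equation}\label{JP}
\begin{aligned}
h^i(F\langle-\theta/n\rangle)&=n^{-g}\chi\big(\Phi^i(F)(n\Theta)\big),\\
h^i(F\langle\theta/n\rangle)&=n^{-g}\chi\big(\Phi^{g-i}(F^\vee)(n\Theta)\big).
\end{aligned}
\end{equation}

\subsection{Tilt stability}
Our references are \cite{BMT,BMS}. Let $Y$ be smooth projective of dimension $d\ge2$, with a finite map to $A$. Put $v_k=k!\,\ch_k\cdot\theta^{d-k}/\theta^d$ on $Y$. The \emph{slopes} of a sheaf are the values of $v_1/v_0$ on its Harder--Narasimhan (HN) factors; torsion has slope $+\infty$.

Let $\cB(Y)$ be the abelian category of complexes with cohomology in degrees $-1,0$, such that $\cH^{-1}$ has slopes $\le0$ and $\cH^0$ has slopes $>0$. For $\alpha>0$, its objects have HN filtrations with respect to
\[
\nu_\alpha=(v_2-\alpha^2v_0)/2v_1\qquad(\nu_\alpha=+\infty\text{ if }v_1=0).
\]
Semistable objects satisfy the Bogomolov inequality $\Delta:=v_1^2-v_0v_2\ge0$. Line bundles proportional to $\theta$, suitably shifted, are semistable. Pullback by an \'etale Galois cover preserves semistability, since HN filtrations descend.

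By \cite[Theorem~1.1]{LLPZ} there is a constant $c$, depending only on $(A,\theta)$, such that $\nu_\alpha$-semistable objects on $A$ satisfy $v_1(v_3-c\sqrt\Delta)\le v_2^2+\alpha^2\Delta$. Pullback by multiplication by $n$ multiplies $v_k$ by $n^{2k}$ and $\alpha$ by $n^2$. Letting $n\to\infty$ we get
\begin{equation}\label{BMT}
v_1v_3\le v_2^2+\alpha^2\Delta .
\end{equation}

If $Y$ is a surface, there are Bridgeland stability conditions with central charges $Z_z=-(v_2-2zv_1+z^2v_0)$, where $z=t+i\alpha$. The value $t=0$ gives $\nu_\alpha$-stability, and changing $t$ amounts to twisting by $-t\theta$. For a semistable object the polynomial $Z_z$ has real roots, so $-2/\alpha\le\partial_t\arg Z_z\le0$. Integrating in $t$, the extreme HN phases at $z=i\alpha$ of any object $F$ satisfy
\begin{equation}\label{phase}
\phi^\pm(F)-t/\alpha\le\phi^\pm(F\otimes L^{-1})\le\phi^\pm(F)\qquad\text{if }L\equiv t\theta,\ t\ge0 .
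\end{equation}

\section{Tilt stability and surface sections of small degree}

We restrict to surfaces whose canonical class is small compared with $\theta$. For $0<\epsilon<1/2$, an \emph{$\epsilon$-cover} is an isogeny $\pi:A'\to A$, together with an ample generator $H$ of $\mathrm{NS}(A')$, such that
\[
\pi^*\theta=NH,\qquad N\ge1/\epsilon,\qquad \beta(H)<\epsilon .
\]
Here $\beta$ is the basepoint-freeness threshold of \cite[\S8]{JP}. By the results there, $H$ is very ample. Moreover, if $M_H$ is the kernel of the evaluation map of $W=H^0(A',H)$, then $M_H\langle yH\rangle$ satisfies IT(0) for $y\ge2\epsilon$.

Such covers exist. By \cite{It}, for $d\gg0$ the condition $\beta<\epsilon$ defines a nonempty open set in the moduli space of polarized abelian varieties of type $(1,\dots,1,d)$. This set meets the polarized isogeny class of $A$, because $\mathrm{Sp}_{2g}(\bQ)$ is dense in $\mathrm{Sp}_{2g}(\mathbb R)$. Composing with a multiplication map makes $N$ as large and divisible as we wish.

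\begin{thm}\label{GM}
Let $E\in\cB(A)$ be $\nu_\alpha$-semistable with $v_1(E)>0$, and let $\delta>0$. For $\epsilon$ small enough, the following holds on every $\epsilon$-cover. If $Y$ is the intersection of $g-2$ very general members of $|H|$, then $E_Y:=\pi^*E|_Y$ lies in $\cB(Y)$ and $\phi^+(E_Y)-\phi^-(E_Y)\le\delta$.
\end{thm}

The proof combines the gap argument of Grauert--M\"ulich with a socle argument modelled on Strano's lifting lemma \cite{St}.

\begin{proof}
The slopes of $\cH^{-1}(E)$ are strictly negative, by semistability. By the Grauert--M\"ulich theorem \cite[Theorem~3.1.2]{HL}, restriction to $Y$ changes the slopes of $\cH^i(E)$ by $O(1/N)$. So $E_Y\in\cB(Y)$. Assume that its phases spread over more than $\delta$.

\emph{Step 1: a gap.} By the Noether--Lefschetz theorem \cite{Mo}, $\mathrm{NS}(Y)=\bZ H$. Thus $v_1$ takes values in $\frac1N\bZ$, and $E_Y$ has at most $Nv_1(E)+1$ HN factors. Take $\epsilon<\alpha\delta/3v_1(E)$. Cutting the HN filtration at its largest gap gives an exact sequence
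\[
0\to F\to E_Y\to Q\to0,\qquad \phi^-(F)-\phi^+(Q)>3\epsilon/N\alpha .
\]

\emph{Step 2: a vanishing.} We claim that $\Hom(F\otimes M_H,Q(-kH))=0$ for $k\ge0$. It suffices to check this after pulling back by multiplication by $n\gg0$ on $A'$. The bundle $n^*M_H$ is $a$-regular with respect to $H$, for $a=\lceil2\epsilon n^2\rceil+g$. Hence it has a presentation
\[
\cO(-bH)^{\oplus}\to\cO(-aH)^{\oplus}\to n^*M_H\to0,\qquad b=a+g+1\le3\epsilon n^2 .
\]
By \eqref{phase}, on the preimage of $Y$ both groups
\[
\Hom(n^*F(-aH),n^*(Q(-kH))),\qquad \Ext^{-1}(n^*F(-bH),n^*(Q(-kH)))
\]
vanish. For complexes in degrees $-1,0$, the group $\Ext^{-1}$ is $\Hom(\cH^0,\cH^{-1})$. So the second vanishing persists when $\cO(-bH)^\oplus$ is replaced by its image in $\cO(-aH)^\oplus$. The claim follows.

Using $0\to\cO(-H)\to W^*\otimes\cO\to M_H^*\to0$ repeatedly, we deduce that
\begin{equation}\label{socle}
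\Ext^1(F,Q(-kH))\longrightarrow S^kW^*\otimes\Ext^1(F,Q)\quad\text{is injective for all }k\ge1 .
\end{equation}

\emph{Step 3: a factorization.} Write $\pi^*E=[U_1\xrightarrow{u}U_0]$ with $U_0$ locally free. No sheaf supported in codimension $\ge2$ maps nontrivially to $\pi^*E$. Hence $U_1$ is reflexive, and so it is locally free near $Y$.

Let $K$ be the fibre of $U_0|_Y\to Q$. It is a sheaf, since $U_0|_Y\to\cH^0(Q)$ is onto. It is locally free, since $\Hom(\cO_p,Q)=0$ for $p\in Y$. We obtain a factorization $U_1|_Y\to K\to U_0|_Y$ of $u$, with $F=[U_1|_Y\to K]$ and $Q=[K\to U_0|_Y]$.

Deformations of this factorization are governed by the complex
\[
\mathcal End(K)\to\mathcal Hom(U_1,K)\oplus\mathcal Hom(K,U_0)\to\mathcal Hom(U_1,U_0),
\]
which, placed in degrees $-1,0,1$, is $R\mathcal Hom(F,Q)$. Consider a square-zero thickening whose ideal $J$ is a vector bundle on $Y$. The usual \v Cech computation gives a functorial obstruction in $\Ext^1(F,Q\otimes J)$. If it vanishes, the extensions form a torsor under $\Hom(F,Q\otimes J)$.

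\emph{Step 4: formal extension.} Let $s\in W^{g-2}$ be the equations of $Y$, and let $I\subset A'\times W^{g-2}$ be the universal intersection. We may take $s$ generic over a countable algebraically closed field of definition of $(A',H,u)$. Spreading out, the factorization extends over a variety mapping smoothly to $W^{g-2}$ at a point above $s$. In particular it extends compatibly to all infinitesimal neighbourhoods $I_k$ of $Y$ in $I$.

Let $Y^{(k)}$ be the $k$-th infinitesimal neighbourhood of $Y$ in $A'$. Suppose that the factorization on $I_{k-1}$ is pulled back from one on $Y^{(k-1)}$. The projection $I_k\to Y^{(k)}$ induces on ideals the natural map
\[
S^k\bC^{g-2}\otimes\cO_Y(-kH)\longrightarrow S^k(\bC^{g-2}\otimes W^*)\otimes\cO_Y .
\]
It factors through the summand $S^k\bC^{g-2}\otimes S^kW^*\otimes\cO_Y$. By \eqref{socle} it is injective on obstruction spaces, so the factorization extends to $Y^{(k)}$. The pullback of this extension is the given one on $I_k$, because $\Hom(F,Q)=0$. By induction we get a factorization on the formal completion of $A'$ along $Y$.

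\emph{Step 5: algebraization.} A complete intersection of dimension $\ge2$ satisfies Grothendieck's effective Lefschetz condition \cite[Theorem~IV.1.5]{Ha1}: formal vector bundles and their morphisms extend to a Zariski neighbourhood. The complement of a neighbourhood of $Y$ has codimension $\ge3$. Taking reflexive extensions, we obtain a factorization $U_1\to\overline K\to U_0$ of $u$ on $A'$. It gives a triangle $\overline F\to\pi^*E\to\overline Q$ which restricts to the sequence of Step~1.

Both $\overline F$ and $\overline Q$ lie in $\cB(A')$. Indeed, take a subsheaf of $\cH^{-1}$, or a quotient of $\cH^0$, and restrict it to general surfaces near $Y$. By properness of Quot schemes, it specializes to a subsheaf of $\cH^{-1}$, or a quotient of $\cH^0$, with the same slope on $Y$. Since $\nu_\alpha(\overline F)>\nu_\alpha(\overline Q)$, this contradicts the semistability of $\pi^*E$.
\end{proof}

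\section{Codimension 3 and the Abel--Prym curve}

Let $X$ satisfy hypothesis (3) of Theorem~\ref{A}. After a translation, there is a nonzero element
\[
s\in H^0(\omega_X(-2\Theta))=\Ext^3(\cO_X,\cO(-2\Theta))=\Ext^2(\cI_X(\Theta),\cO(-\Theta)).
\]
It defines an exact sequence in $\cB(A)$:
\begin{equation}\label{E}
0\to\cO(-\Theta)[1]\to E\to\cI_X(\Theta)\to0 .
\end{equation}
One has $(v_0,v_1,v_2,v_3)(E)=(0,2,0,0)$. The equality $v_3(E)=0$ says exactly that $X$ has twice the minimal class.

\begin{lem}\label{stable}
$E$ is $\nu_\alpha$-semistable for $0<\alpha<1$.
\end{lem}
\begin{proof}
The outer terms of \eqref{E} have $v_1=1$ and no nonzero subobject with $v_1=0$. So they are stable, and $E$ has no such subobject either.

If $E$ is unstable, its first HN factor $F$ has $v_1(F)=1$ and $\nu_\alpha(F)>0$. As $\nu_\alpha(\cO(-\Theta)[1])<0$, the map $F\to\cI_X(\Theta)$ is nonzero, hence injective in $\cB(A)$. Thus $F$ is a sheaf of positive rank, and $v_2(F)>\alpha^2v_0(F)>0$. Integrality and the Bogomolov inequality force $v_0(F)=v_2(F)=1$.

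Therefore $F=\cI_{X'}(\Theta)$ for a subscheme $X'\supset X$ of codimension $3$. Since $F\to\cI_X(\Theta)$ lifts to $E$, the section $s$ maps to zero in $H^0(\omega_{X'}(-2\Theta))$. But $\omega_X\to\omega_{X'}$ is injective, a contradiction.
\end{proof}

The next argument adapts the use of isogenies and Riemann--Roch in \cite{BMS}.

\begin{prop}\label{curve}
$\Phi(E)=\cL[1-g]$ for a Cohen--Macaulay sheaf $\cL$ of dimension $1$.
\end{prop}
\begin{proof}
Fix $0<\delta<1$. On an $\epsilon$-cover, take a very general flag of linear sections $Y_2\subset\dots\subset Y_g=A'$ with $\dim Y_k=k$, and put
\[
h^i_k(j)=h^i(Y_k,\pi^*E(jH))/(N^kH^g).
\]
The restriction sequences give
\begin{equation}\label{diff}
-\tfrac1Nh^{i-1}_{k-1}(j)\le h^i_k(j)-h^i_k(j-1)\le\tfrac1Nh^i_{k-1}(j).
\end{equation}
Fix an integer $R\ge2$ such that $\cI_X\langle x\theta\rangle$ satisfies IT(0) for $x\ge R$. We only consider $|j|\le RN$, and implied constants depend only on $X$ and $R$. We record three facts, which follow from \eqref{E} and the Koszul complex of $Y_k$.
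\begin{itemize}
\item $h^i_k(RN)=0$ for $i>0$.
\item $h^0_k(-RN)=0$. Also $h^1_k(-RN)=0$ for $k\ge4$, since $\pi^{-1}(X)\cap Y_k$ is reduced of positive dimension.
\item $h^i_2(j)=O(1)$, since $E_{Y_2}$ is an extension of $\cO(NH)$ by $\cO(-NH)[1]$.
\end{itemize}
We claim that, for $\epsilon$ small and $2\le k\le g$,
\begin{equation}\label{claim}
\begin{gathered}
h^0_k(j)=0\ \text{ for }j\le-\delta N,\qquad h^{k-1}_k(j)=0\ \text{ for }j\ge\delta N,\\
h^i_k(j)=O(\delta)\ \text{ for }0<i<k-1 .
\end{gathered}
\end{equation}

Apply Lemma~\ref{stable} and Theorem~\ref{GM} with $\alpha=\delta/4$. For $\epsilon$ small, the HN factors of $E_{Y_2}$ have $|\nu_\alpha|<\delta/8$. If $l\ge\delta N/2$, then $\cO(lH)$ has $\nu_\alpha>\delta/8$ and $\cO(-lH)[1]$ has $\nu_\alpha<-\delta/8$. So there are no nonzero maps $\cO(lH)\to E_{Y_2}$ or $E_{Y_2}\to\cO(-lH)[1]$. Since $K_{Y_2}=(g-2)H$, Serre duality gives \eqref{claim} for $k=2$. The two vanishings then follow for all $k$ from \eqref{diff}.

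For $k=3$, summing \eqref{diff} over $O(\delta N)$ values of $j$ gives $h^0_3(0),h^2_3(0)=O(\delta)$. Moreover $h^{-1}_3(0)=h^3_3(0)=0$. By Riemann--Roch,
\[
h^0_3(0)-h^1_3(0)+h^2_3(0)=v_3(E)/6+O(1/N)=O(1/N).
\]
Hence $h^1_3(0)=O(\delta)$. The right inequality in \eqref{diff} extends this bound to $j>0$, and the left one extends it to $j<0$.

For $k\ge4$ we use induction. We bound $h^1_k$ by summing the right inequality from $-RN$. We bound $h^i_k$, for $2\le i\le k-2$, by summing the left inequality from $RN$. This proves \eqref{claim}.

Take $k=g$ and let $\delta\to0$. For rational $0<x<1$, we find that $h^i(E\langle x\theta\rangle)=0$ for $i\ne0$, and $h^i(E\langle-x\theta\rangle)=0$ for $i\ne g-1$. By \eqref{JP}, there are sheaves $\cL,\cL'$ with $\Phi(E)=\cL[1-g]$ and $\Phi(E^\vee)=\cL'[-g]$. Duality gives $\cL^\vee[g-1]=(-1)^*\cL'$, so $\cL$ is Cohen--Macaulay of dimension $1$.
\end{proof}

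\begin{proof}[Proof of Theorem~\ref{A} under hypothesis (3)]
Since $\dim X=g-3$, we have $\Phi^{g-1}(\cI_X(\Theta))=0$. So the transform of \eqref{E} gives a surjection $\cO(\Theta)\to\cL$, and $\cL=\cO_\Gamma(\Theta)$ for a curve $\Gamma$ without embedded points. From $v_1(E)=2$ and $v_0(E)=0$ we see that $\Gamma$ has twice the minimal class and $\chi(\cL)=0$. Thus $p_a(\Gamma)=2g+1$. If $\Gamma$ is not integral, it contains a curve of minimal class and $A$ is a Jacobian. Assume from now on that $\Gamma$ is integral.

\emph{Symmetry.} By inversion, $\Phi(\cL)=(-1)^*E[-1]$. Hence $E$ is a complex of two vector bundles in degrees $-1,0$, and
\begin{equation}\label{gens}
h^0(\cL\otimes P_{-a})=\text{the minimal number of generators of $\cI_X$ at $a$}.
\end{equation}
So $E^\vee[1]$ also lies in degrees $-1,0$. Dualizing \eqref{E} shows that $s$ trivializes $\omega_X(-2\Theta)$, and that $E^\vee[1]$ has cohomology sheaves $\cO(-\Theta)$ and $\cI_X(\Theta)$. This extension does not split, as $\cI_X$ has projective dimension at least $2$. The extension group is $H^0(\cO_X)=\bC$, so $E^\vee[1]\cong E$ and $\cL'\cong\cL$.

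It follows that $-1$ induces an involution $\iota$ of $\Gamma$. Moreover, for each $M=\cL\otimes P_{-a}$ there is an isomorphism $M\otimes\iota^*M\cong\omega_\Gamma$. There is a sign $\varepsilon$ such that, for local sections $t,t'$ of $M$,
\[
\iota^*(t\cdot\iota^*t')=\varepsilon\,t'\cdot\iota^*t\quad\text{in }\omega_\Gamma .
\]

\emph{The sign.} Take for $a$ a smooth point of $X$, so that $h^0(M)=3$. The linear part at $a$ of a minimal matrix representing $E$ is the Petri pairing
\[
\mu(t,t')=\langle t\cdot\iota^*t',\ \cdot\ \rangle\in H^1(A,\cO_A)^*,\qquad t,t'\in H^0(M).
\]
As $\iota$ acts by $-1$ on $H^1(A,\cO_A)$, we have $\mu(t,t')=-\varepsilon\mu(t',t)$.

This matrix is also a minimal presentation of $\cI_X$. So in a suitable basis $\mu=K(x)B$, where $B$ is invertible and $K(x)$ is the skew Koszul matrix of three independent linear forms $x$. If $\mu$ were symmetric, comparing its left and right kernels would give $B^{-1}x\in\bC x$ for all $x$. Then $B$ would be scalar and $\mu$ skew, which is absurd. Hence $\varepsilon=1$.

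Let $t$ generate $M$ near a fixed point of $\iota$. Then $t\cdot\iota^*t$ is an invariant generator of $\omega_\Gamma$. No such generator exists at a smooth fixed point, so all fixed points of $\iota$ are singular.

\emph{The singularities.} Let the normalization $\Gamma^\nu$ have genus $2g+1-\delta$, and let $\iota$ have $2r$ fixed points on it. The anti-invariant part of $J\Gamma^\nu$ has dimension $g+(r-\delta)/2$ and surjects onto $A$. Thus $r\ge\delta$.

A singular point with $k$ branches fixed by $\iota$ contributes at least $\max(1,k-1)\ge k/2$ to $\delta$. The contribution equals $k/2$ only for a node with both branches fixed. Hence $r=\delta$, and $\Gamma\to\Gamma/\iota$ is an admissible cover.

Restriction of line bundles gives an isogeny from $A=\Pic^0(A)$ to its Prym variety. The polarization of $J\Gamma^\nu$ induces twice a principal polarization on the Prym variety. It induces $2\theta$ on $A$, because $\Gamma$ has twice the minimal class \cite{We2}. So the isogeny is an isomorphism of ppav. Finally, $\varepsilon=1$ says that $M$ has norm $\omega_{\Gamma/\iota}$. By \eqref{gens}, the map $a\mapsto\cL\otimes P_{-a}$ identifies $A$ with $P^-$ and $X$ with $V^2$.
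\end{proof}

\section{Dimension at least 8}

Let $X$ satisfy hypothesis (1) or (2) of Theorem~\ref{A}. Let $\nu:X^\nu\to X$ be the normalization, and put $d=g-3$. Since $\omega_X=\nu_*\omega_{X^\nu}$, the next two propositions show that $X$ satisfies hypothesis (3). This will complete the proof of Theorem~\ref{A}.

We use Debarre's connectedness theorem \cite{De2} in the following form. Let $V_1,V_2$ be normal projective varieties, finite over a simple abelian variety $B$, with $\dim V_1+\dim V_2>\dim B$. Then $V_1\times_BV_2$ is nonempty, and it is connected if $V_2\to B$ factors through no nontrivial isogeny.

\begin{prop}
$\omega_{X^\nu}\cong\nu^*(\cO(k\Theta)\otimes P_a)$ for some $k\in\bZ$ and $a\in A$.
\end{prop}
\begin{proof}
In case (1) let $Y=A$. In case (2) let $Y\subset A$ be a general linear section of dimension $8$. Put $W=X\cap Y$. It is normal of dimension $w\ge5$, and in case (2) it lies in $X_{\rm reg}$.

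We first show that $W\to A$ induces an isomorphism of algebraic fundamental groups. In case (1) this is a corollary proved in \cite{De2}. In case (2), $\pi_1(W)=\pi_1(X_{\rm reg})$ by the Lefschetz theorem. So a connected finite \'etale cover $W'$ of $W$ extends to a normal finite cover $X'$ of $X$, \'etale over $X_{\rm reg}$. Factor $X'\to A$ through a maximal isogeny $B\to A$. Then $W'\times_BX'$ is connected, is \'etale over $W'$, and contains the diagonal. Hence $W'$ is a component of $W\times_AB$.

Moreover $W\times_AB$ is connected for every isogeny $B\to A$. Otherwise $X\times_AB$ would have two components, and by the nonemptiness statement they would meet over $W$. This proves the isomorphism.

Consequently $H_1(W,\bZ)=H_1(A,\bZ)$. So $\Pic^0(W)=\Pic^0(A)$ and $H^2(W,\bZ)$ is torsion free. By the Hochschild--Serre spectral sequence, $H^2(A,\bZ/\ell)\to H^2(W,\bZ/\ell)$ is injective for every prime $\ell$. Thus $\theta|_W$ is primitive.

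We now follow Hartshorne's proof of Barth's theorem \cite{Ha2}. The cycle $K_X$ has class $k\theta^4/3$ in $A$, for some $k\in\bQ$. Let $j:W\to Y$ be the inclusion and put $u=c_1(\omega_X|_W)-k\theta$. Then $j_*(u\cap[W])=0$. Restricting this class to $W$ gives $u\,\theta^3/3=0$. Hence $u\,\theta^{w-1}=u^2\theta^{w-2}=0$, and $u=0$ by the Hodge index theorem.

Therefore $k\in\bZ$, and $\omega_X|_W$ is the restriction of some $\cO(k\Theta)\otimes P_a$. In case (2) we conclude by the injectivity of $\mathrm{Cl}(X^\nu)\to\Pic(W)$ for general $W$ \cite{RS}.
\end{proof}

\begin{prop}
One has $k\ge2$.
\end{prop}
\begin{proof}
Let $j:\widetilde X\to A$ be a resolution of $X$, and let $i\le d$. The Hodge structure $j_*H^i(\widetilde X)$ has level at most $i$. As $A$ is Hodge generic, it lies in $\theta^3H^i(A)$. Also $j_*j^*=\theta^3/3$ is injective on $H^i(A)$. So
\[
H^\bullet(\cO_{\widetilde X})=H^{\le d}(\cO_A)\oplus\ker j_*
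\]
as modules over $H^\bullet(\cO_A)$.

For general $v\in H^1(\cO_A)$, the complex $(H^\bullet(\cO_{\widetilde X}),\cup\,v)$ is exact in degrees $<d$, by generic vanishing \cite[Theorem~1.2]{EL}. The first summand contributes $\binom{g-1}{d}$ to its cohomology in degree $d$. Hence
\begin{equation}\label{lower}
\chi(\omega_{\widetilde X})\ge(g-1)(g-2)/2 .
\end{equation}
In particular $k\ge1$. Suppose that $k=1$. We combine Pardini's covering trick \cite{Pa} with Castelnuovo's method.

Let $X_n$ be the pullback of $X^\nu$ by multiplication by $n$, where $3\mid n$. It is connected, and $\omega_{X_n}=\cO(mH)$ with $m=n^2/3$ and $H\equiv3\theta$ very ample. Its degree is $D=n^{2g}g!/3m^d$. A general curve section $C$ has $\omega_C=\cO(m'H)$, where $m'=m+d-1$.

Let a general hyperplane section of $C$ impose $a_l+1$ conditions on $H^0(C,lH)$. By uniform position \cite[Chapter~III]{ACGH}, $a_i+a_l\le a_{i+l}$ for $i+l\le m'$. Put $s_l=a_0+\dots+a_l$. Then $s_l\le(l+1)a_l/2$, so $s_l/l(l+1)$ is nondecreasing for $l\le m'$. As $s_{m'}\le m'D/2$, we obtain
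\[
h^0(C,lH)=l+1+s_l\le l+1+\binom{l+1}2\frac Dm\qquad(0\le l\le m').
\]
Summing over successive hyperplane sections, and using generic vanishing, we get
\[
n^{2g}\chi(\omega_{\widetilde X})\le h^0(X_n,mH)\le\binom{m+d}{d}+\binom{m+d}{d+1}\frac Dm .
\]
Letting $n\to\infty$ gives $\chi(\omega_{\widetilde X})\le g(g-1)/3$. For $g>6$ this contradicts \eqref{lower}.
\end{proof}

\section{Surfaces and convolution with curves}

Let $S\subset A$ be a surface of twice the minimal class. We study sheaves on $S$ through the first Chern characters of their transforms.

\begin{lem}\label{neg}
Let $F$ be a torsion-free sheaf on a subvariety of positive dimension. Then $\Phi^0F$ is reflexive, and each of its nonzero subsheaves has $v_1<0$.
\end{lem}
\begin{proof}
It is the kernel of a map of vector bundles, hence reflexive. Evaluation at sufficiently many general points $z$ embeds it in a direct sum of copies of the $P_z$. So its subsheaves have $v_1\le0$. If equality holds, the reflexive hull of the subsheaf is a sum of some of the $P_z$. A second, disjoint, set of points shows that this sum is zero.
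\end{proof}

Let $F$ be a Cohen--Macaulay sheaf of rank one on $S$. Put $F^D=\mathcal Hom(F,\omega_S)$ and $r(F)=\operatorname{rk}\Phi^0F$. Then $\Phi F$ is a complex of vector bundles in degrees $0,1,2$, with dual $(-1)^*\Phi(F^D)[2]$. By Lemma~\ref{neg}, $\Phi^0F$ has negative slopes and $\Phi^2F$ has positive slopes. So there is a triangle
\begin{equation}\label{BR}
B_F\to\Phi(F)[1]\to R_F[-1],\qquad B_F,R_F\in\cB(A),\quad\cH^{-1}(B_F)=\Phi^0F .
\end{equation}
Put $u(F)=v_1(B_F)$ and $e(F)=-v_2(B_F)$.

Call an object of $\cB(A)$ \emph{regular} if it has no nonzero subobject with $v_1=0$. Such a subobject of $B_F$ would be a sheaf supported in codimension $\ge2$, and these do not map to $\Phi(F)[1]$. So $B_F$ is regular. Let $R_F^\infty\subset R_F$ be the largest subobject with $v_1=0$. By the Bogomolov inequality $v_2(R_F^\infty)\ge0$.

Modulo complexes supported in codimension $\ge3$, the functor $(\cdot)^\vee[1]$ sends regular objects into $\cB(A)$, and objects with $v_1=0$ into $\cB(A)[-1]$ (cf.\ \cite[\S5.1]{BMT}). So it takes $R_F/R_F^\infty$ to $(-1)^*B_{F^D}$. Since $v_2(\Phi F)=2$, we obtain
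\begin{equation}\label{sum}
v_1(\Phi F)=u(F^D)-u(F),\qquad e(F)+e(F^D)+v_2(R_F^\infty)=2 .
\end{equation}

\subsection{Convolution}
Let $C$ be a general intersection of $g-1$ members of $|3\Theta|$. Let $c:C\to A$ be the restriction of multiplication by $n$, and write $c_*[C]=\lambda\theta^{g-1}/(g-1)!$. Let $V$ be a general line bundle on $C$ with $\chi(V)=0$, and put $T(G)=G*c_*V$. This functor has the following properties.
\begin{enumerate}[(T1)]
\item $v_k(TG)=\lambda(g-k)\,v_{k+1}(G)$.
\item If $G$ is a sheaf, $TG$ lies in degrees $0,1$. For $G$ fixed and $n\gg0$, we have $\cH^0(TG)=0$ if $G$ has negative slopes, and $\cH^1(TG)$ is torsion if $G$ has positive slopes.
\item $T(\Phi(F)[1])=\Phi(F\otimes U)$, where $U=(-1)^*\Phi^1(c_*V)$. The sheaf $U$ has rank one on an integral divisor $D\equiv\lambda\theta$, and $F\otimes U$ is torsion free of rank one on the integral curve $S\cap D$.
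\end{enumerate}

Property (T1) is the formula for Pontryagin products of minimal classes. For (T2), the general fibre of $TG$ is the cohomology of $V\otimes c^*G'$, for a translate $G'$ of $G$. By the Grauert--M\"ulich theorem, the slopes of $c^*G'$ tend to $-\infty$, respectively $+\infty$, with $n$. Also $\cH^0(TG)$ is torsion free when $G$ is. For torsion $G$, every $n$ works.

For (T3), note that $D$ is the preimage of a general translate of the theta divisor of $JC$. By Kleiman's transversality theorem, $D$ and its pullback to the normalization of $S$ are normal. Both are connected, being ample. Finally $U$ has a locally free resolution of length one, so $F\otimes U$ is Cohen--Macaulay.

\begin{lem}\label{pos}
Let $0\ne B\subset B_F$ be a subobject with $B_F/B$ regular. Then $v_2(B)\le-1$. In particular $e(F)\ge1$ whenever $u(F)>0$.
\end{lem}
\begin{proof}
Let $G$ be the cone of $B\to\Phi(F)[1]$. Its lowest cohomology sheaf is $\cH^{-1}(B_F/B)$, which has negative slopes. By (T2), $TG$ lies in degrees $\ge0$ for $n\gg0$. So $TB$ lies in degrees $0,1$, the sheaf $\cH^0(TB)$ embeds in $\Phi^0(F\otimes U)$, and $\cH^1(TB)$ is torsion. The rank of $\cH^0(TB)$ is $\lambda g\,v_1(B)>0$. Lemma~\ref{neg} gives $v_1(TB)<0$, and we conclude by (T1).
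\end{proof}

\begin{prop}\label{one}
If $u(F)>0$ and $u(F^D)>0$, then $u(F)=1$. Moreover $\Phi^0F$ is either zero or a line bundle of class $-\theta$.
\end{prop}
\begin{proof}
By Lemma~\ref{pos} and \eqref{sum}, $e(F)=1$ and $v_2(R_F^\infty)=0$. We first use the irreducibility of $S$ to show that $v_3(B_F)\ge1$.

The part of slope $0$ of $\cH^{-1}(R_F)$ is $\cH^{-1}(R_F^\infty)$, which is semistable with $v_1=v_2=0$. By \cite[Theorem~2]{Si}, its reflexive hull is an iterated extension of line bundles $P_a$. Since $V$ is general and $n\gg0$, it follows that $TR_F$ lies in degrees $\ge0$.

Extend scalars to $\bC(A)$. Let $T'$ be convolution with $c_*V\otimes P_a$, where $a$ is the generic point of $A$. The corresponding sheaf $U'$ is the generic translate of $U$. From \eqref{BR} we get a triangle
\[
B':=T'TB_F[1]\longrightarrow\Phi(F\otimes U\otimes U')\longrightarrow T'TR_F .
\]
Here $F\otimes U\otimes U'\cong\cO_Z$, where $Z$ is the generic fibre of the difference map $(S\cap D)\times D\to A$. So the middle term is geometrically a sum of $2\lambda^2g(g-1)$ distinct line bundles $P_z$, permuted transitively by the Galois group. Its nonzero subsheaves of smaller rank defined over $\bC(A)$ therefore have $v_1<0$.

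The last term of the triangle lies in degrees $\ge0$. So $B'$ lies in degrees $0,1$, and $\cH^0(B')$ is a subsheaf of the middle term. The sheaf $\cH^1(B')=\cH^1(T'\cH^1(TB_F))$ is torsion. By (T1), $\cH^0(B')$ has rank $\lambda^2g(g-1)$. Hence
\[
0>v_1(B')=-\lambda^2(g-1)(g-2)\,v_3(B_F),
\]
as claimed.

Suppose that $u:=u(F)\ge2$. If $B_F$ is $\nu_\alpha$-unstable, its first HN factor $B$ has $0<v_1(B)<u$ and $v_0(B)\ge-r(F)$. Also $v_2(B)\le-1$, by Lemma~\ref{pos}. For small $\alpha$ this gives
\[
2\nu_\alpha(B)\le\frac{\alpha^2r(F)-1}{u-1}<\frac{-1-\alpha^2v_0(B_F)}{u}=2\nu_\alpha(B_F),
\]
which is absurd. So $B_F$ is semistable for all small $\alpha$. Then \eqref{BMT} gives $u\,v_3(B_F)\le1$, a contradiction. Thus $u=1$.

Suppose that $\Phi^0F\ne0$. Then $v_1(\Phi^0F)=-1$, and $\cH^0(B_F)$ is supported in codimension $\ge2$. Hence $v_2(\Phi^0F)\ge e(F)=1$. By Lemma~\ref{neg}, $\Phi^0F$ is slope stable and reflexive. The Bogomolov inequality shows that it has rank one.
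\end{proof}

\subsection{The bound}
\begin{proof}[Proof of Theorem~\ref{B}]
Put $M=\omega_S(-\Theta)$ and $L=M^D=\mathcal End(\omega_S)(\Theta)$. As $L\supset\cO_S(\Theta)$, we have $r(L)>0$ and $u(L)>0$. Serre duality gives $\chi(\omega_S)=\chi(L(-\Theta))$ and $\chi(L)\le r(L)+r(M)$. By Riemann--Roch and \eqref{sum},
\begin{equation}\label{RR}
\chi(\omega_S)\le g(g-1)+g\big(u(M)-u(L)\big)+r(L)+r(M).
\end{equation}

Suppose first that $u(M)=0$, so that $r(M)=0$. The function $f(x)=h^0(L\langle x\theta\rangle)$ vanishes for $x<-1$. It is convex, as in \cite{BPS}: on any isogeny cover, two general sections of a very ample bundle form a regular sequence on the pullback of $L$, so second differences of $h^0$ are nonnegative. By \eqref{JP}, the left derivative of $f$ at $0$ is $-g\,v_1(\Phi^0L)\le g\,u(L)$. Hence $r(L)=f(0)\le g\,u(L)$, and \eqref{RR} gives $\chi(\omega_S)\le g(g-1)$.

Suppose now that $u(M)>0$. Proposition~\ref{one} gives $u(L)=u(M)=1$ and $r(L),r(M)\le1$, which proves the bound. If equality holds, then $\Phi^0M$ is a line bundle of class $-\theta$. The inverse transform of $\Phi^0M\to\Phi M$ is a nonzero map $\cO(\Theta)\otimes P_{-a}\to M$. It induces an injection $L\otimes P_{-a}\to M$. Its cokernel has finite length, since $v_1(\Phi L)=v_1(\Phi M)=0$. Both sheaves are Cohen--Macaulay, so this injection is an isomorphism. This proves (1), and (2) follows from Theorem~\ref{A}.

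For (3), let $\chi^\pm$ be the even and odd parts of $\chi(\cO_S)$ under $-1$. At a $2$-torsion double point, $S$ is a complete intersection of $g-3$ odd equations and one even equation. So $-1$ has alternating trace zero on the fibre of the Koszul complex. The holomorphic Lefschetz formula gives $\chi^+=\chi^-$.

By hard Lefschetz, $H^i(\cO_A)\to H^i(\cO_S)$ is injective for $i\le2$. Thus $H^1(\cO_S)$ is odd and $\chi^+\ge1+\binom g2$. So equality holds in (1).

If $S$ is smooth, then $-1$ acts freely on it and $K_S\equiv2\theta$. The quotient has $q=0$, $\chi=1+\binom g2$ and $K^2=4g(g-1)$. By Noether's formula its second Betti number is $2g(g-1)+10$. This is at least $b_2(A)=2g^2-g$, so $g\le10$.
\end{proof}

\begin{rem}\label{sharp}
Let $C$ be a very general curve of genus $g$. The surface $C-C\subset JC$ has twice the minimal class, and its normalization is obtained by contracting the diagonal of $C\times C$. The resulting singularity has geometric genus $g+1$. So $\chi=(g-1)^2+g+1$, and the bound of Theorem~\ref{B} is attained.
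\end{rem}

\section{Dimension 5 and Prym semicanonical pencils}

We recall the following from \cite[\S7]{LNR}. The Prym map $\cP_6$ has degree $27$, and $\cP_6(\cT^o_6)$ has codimension one. The ramification divisor $\cU_{6,0}$ and the antiramification divisor $\cU$ both dominate $\cN_0'$. For a non-hyperelliptic smooth cover outside $\cU_{6,0}$, the surface $V^2$ is singular exactly when the cover lies in $\cU\cup\cT^o_6$. It remains to examine the boundary divisor $\Delta_0^{ram}$.

\begin{lem}\label{ram}
For a general cover in $\Delta_0^{ram}$, the surface $V^2$ is smooth.
\end{lem}
\begin{proof}
The base curve is obtained from a general curve $C_0$ of genus $5$ by gluing two general points $p,q$. The locus $V^2$ is smooth at $M$ if $h^0(M)=3$ and the Prym--Petri map $\bigwedge^2H^0(M)\to H^0(\omega_\tC)^-$ is injective. Otherwise the kernel contains some $t\wedge t'\ne0$, since the target has dimension $5$. Then $t'/t$ is $\iota$-invariant. It defines a base-point-free pencil $D$ on $C_0$ with $K_{C_0}+p+q-2D$ effective, so $\deg D$ is $4$ or $5$.

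If $\deg D=5$, then $2D\sim K_{C_0}+p+q$. As $p$ and $q$ vary, such square roots form a connected \'etale cover of $C_0\times C_0$. This cover contains $\kappa+p$ for an ineffective theta-characteristic $\kappa$, and $h^0(\kappa+p)=1$. So for general $p,q$ no square root moves in a pencil.

If $\deg D=4$, then $|2D|$ fails to separate $p$ and $q$. But $2D\not\sim K_{C_0}$ and $C_0$ has no involution, so $|2D|$ maps $C_0$ birationally into $\mathbb P^3$. Hence each $D$ gives finitely many pairs $(p,q)$. Since $W^1_4(C_0)$ is a curve, a general pair does not occur.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
A very general ppav of dimension $5$ is the Prym variety of exactly $27$ admissible covers, all smooth. Their surfaces $V^2$ have $\chi=22$ by \eqref{chV}, and no two are translates by \cite{LN}. There are no others, by Theorem~\ref{B}.(2). This proves (1), and shows that $\cV_{\max}\ne\cA_5$.

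For a general cover in $\cU$ or $\cT^o_6$, the surface $V^2$ is integral by Section~\ref{prym}. It is also singular, and has a symmetric translate. So both divisors in (2) lie in $\cV_{\max}$.

Conversely, a very general point of a divisorial component of $\cV_{\max}$ is Hodge generic and is not a Jacobian. By Theorem~\ref{B}.(2), it is the Prym variety of an irreducible admissible cover with singular $V^2$. Hence the component is dominated by a divisor of such covers. By Lemma~\ref{ram} this divisor meets $\cR_6$. It is therefore $\cU_{6,0}$, $\cU$ or $\cT^o_6$.
\end{proof}

\begin{rem}
Singular symmetric surfaces with smaller $\chi$ do exist. Let $C$ be a very general hyperelliptic curve of genus $5$, and let $\eta\in JC$ be the $2$-torsion point given by six Weierstrass points. The double cover of $JC$ defined by $\eta$ has two further principally polarized quotients of degree $2$. The preimage of $W_2(C)-g^1_2$ embeds in each of them, because $\eta\notin W_2-W_2$. It is symmetric and singular, of twice the minimal class, with $\chi=12$. We do not know whether these ppav lie in $\cV_{\max}$.
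\end{rem}

For $g=10$, the smooth surfaces allowed by Theorem~\ref{B}.(3) have $q=10$, $K^2=720$ and $\chi=92$. These are the invariants of double EPW surfaces, whose Albanese varieties are intermediate Jacobians of Gushel--Mukai threefolds \cite{DK}. This suggests a counterpart of Theorem~\ref{B}.(2) in the largest possible dimension.

\begin{quest}
Let $S$ be a smooth surface as in Theorem~\ref{B}.(3), with $g=10$. Is $S$ a double EPW surface?
\end{quest}

\end{document}
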